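\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cN}{{\cal N}}

\begin{document}

\title{The onset of clustering in random graph coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine rigorously, for a large number $q$ of colors, the average
connectivity at which the proper colorings of a random graph split into
extensively separated clusters. It is $c_{\rm cl}=q[\ln q+\ln2-1+o(1)]$.
Below $c_{\rm cl}$, all colorings are connected by moves of polylogarithmic
size. Above it there are exponentially many clusters, separated by extensive
energy barriers, and we compute their complexity to leading order in $q$.
The threshold lies about $q\ln\ln q$ below the value given by the
zero-temperature cavity method. We also show that single-vertex moves connect
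all colorings up to connectivity $(1-o(1))q\ln q$.
\end{abstract}

\maketitle

A proper $q$-coloring of a graph gives each vertex one of $q$ colors so that
the two ends of every edge differ. In computer science this is a basic
constraint satisfaction problem. In physics the proper colorings are the
zero-energy states of the Potts anti-ferromagnet. In both fields one wants to
know whether any coloring can be deformed into any other by small changes,
since this decides what a local dynamics can reach.

We consider the random graph $G$ on $N$ vertices with edge probability $c/N$.
Mulet, Pagnani, Weigt and Zecchina \cite{MPWZ} used the cavity method to
predict two transitions as $c$ grows. At the first, the colorings split into
$e^{N\Sigma}$ extensively separated clusters, where $\Sigma$ is called the
complexity. At the second, $c_q$, they disappear. These authors identified the
first transition with the point $c_d$ where their cavity equation acquires a
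non-trivial solution. For large $q$ that point is
$c_d=q[\ln q+\ln\ln q+1-\ln2+o(1)]$ \cite{KPW,ZK}. The present paper is about
the first transition.

We first recall what is known. The threshold $c_q$ is located up to a bounded
additive error \cite{AN,CV}. Recently the M\'ezard--Parisi formula was proved
for the Potts anti-ferromagnet \cite{Pan}, and the cavity value of the
satisfiability threshold was confirmed for $k$-SAT \cite{AV}. Rigorous work on
clustering has concentrated on {\it typical} colorings. Achlioptas and
Coja-Oghlan \cite{ACO} showed that they shatter above $(1+o(1))q\ln q$, and
Molloy \cite{Mol} that they freeze at $q[\ln q+\ln\ln q+1+o(1)]$. The
reconstruction threshold on trees is $q[\ln q+\ln\ln q+O(1)]$ \cite{Sly}. For
the geometry and sampling of typical colorings at lower connectivity, see
\cite{HP,GZ}. None of these results says when clusters first exist, because
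atypical clusters may come earlier, as Zdeborov\'a and Krzakala pointed out
\cite{ZK}. To our knowledge, the set of {\it all} colorings was known to be
connected only for $c\le(1+o(1))q$ \cite{DFFV}, which left a gap of a factor
$\ln q$. We close this gap and find the threshold up to an error $o(q)$. It
differs from $c_d$.

For $\sigma\in\{1,\dots,q\}^N$, the Hamiltonian
\begin{equation}
H(\sigma)=\sum_{uv\in E(G)}{\bf 1}\{\sigma(u)=\sigma(v)\}
\end{equation}
vanishes exactly on proper colorings. We use two notions of cluster. A
{\it jump} of size $J$ passes between two proper colorings that differ on at
most $J$ vertices, and $\cN(J)$ is the number of connected components under
such jumps. Two proper colorings lie in the same {\it $\delta$-valley} if they
are joined by single-vertex changes along which $H\le\delta N$, and
$\cN^*(\delta)$ is the number of $\delta$-valleys. Put
\begin{equation}\label{eq:Sigma}
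\ell=\frac cq,\qquad \gamma=\ell-\ln q,\qquad
\Lambda=e^{-1-\gamma}\ln q,\qquad
\Sigma(c)=\ln q-\frac\ell2-\Lambda .
\end{equation}
For bounded $\gamma$ we have $\Sigma(c)=(\frac12-e^{-1-\gamma})\ln q+O(1)$. The
leading term changes sign at $\gamma_*=\ln2-1$. We write w.h.p.\ for ``with
probability tending to one as $N\to\infty$''.

\medskip\noindent{\bf Theorem.} {\it Let $0<\epsilon<1/10$ and
$q\ge q_0(\epsilon)$, and fix $c>0$. There are $C,\delta>0$, independent of
$N$, such that the following hold w.h.p.

(I) If $c\le q(\ln q+\gamma_*-\epsilon)$, then $\cN(\ln^CN)=1$.

(II) If $q(\ln q+\gamma_*+\epsilon)\le c\le(2-\epsilon)q\ln q$, then
\begin{equation}\label{eq:main}
\Sigma(c)-\epsilon^2\ln q\le\frac1N\ln\cN^*(\delta)
\le\frac1N\ln\cN(\ln^CN)\le\Sigma(c)+\epsilon^2\ln q .
\end{equation}

(III) If $c\le q(\ln q-\ln\ln q+\ln2-\epsilon)$, then $\cN(1)=1$.}
\medskip

In the range of (II), concavity gives $\Sigma(c)\ge(\epsilon/4)\ln q$, so the
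number of valleys is exponentially large.

The proof has three parts. We define a rigid structure and bound its
probability. We then show that it is the only obstacle to recoloring, which
gives (I), (III) and the upper bound in (II). Finally we construct the valleys.

Terms $o(N)$ refer to $N\to\infty$. Other $o$ and $O$ terms refer to
$q\to\infty$ at fixed $\epsilon$, uniformly in $c$. We realize $G$ as a
multigraph with independent Poisson edge multiplicities of mean $-\ln(1-c/N)$.
Replacing this mean by $c/N$ changes our estimates only by factors $e^{o(N)}$.
Edges are counted with multiplicity, except in $H$. Standard union bounds give
the following w.h.p.

(G1) For each $\eta>0$ there is $\xi>0$ such that every set of $t\le2\xi N$
vertices spans at most $(1+\eta)t$ edges and touches at most $\eta N$ edges.

(G2) There are at most $(c+1)N$ edges, all degrees are at most $\ln N$, and only
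$o(N)$ vertices lie on cycles shorter than $g=\ln N/[2\ln(c+2)]$.

By (G1), a jump of size $\delta'N$ stays inside a $\delta$-valley if $\delta'$
is small. This proves the middle inequality of (\ref{eq:main}), and shows that
distinct valleys are at extensive Hamming distance. All first moments below are
restricted to graphs with at most $(c+1)N$ edges, so that sums over edge counts
have polynomially many terms. We write $h(u)=(1+u)\ln(1+u)-u$ and recall that
$h(u)/u^2$ is decreasing on $[-1,\infty)$.

\medskip
We begin with the obstacle. Let $S$ be a set of $s\ge1$ vertices, properly
colored by $\sigma$ from a palette $K$ of $k\ge q/3$ colors, and linearly
ordered. Consider the pairs $(v,a)$ with $v\in S$ and
$a\in K\setminus\{\sigma(v)\}$. Call a pair {\it empty} if $v$ has no edge to
the color class $S_a\subseteq S$. Call it {\it weak} if it is empty, or if there
is exactly one such edge and it leads upward in the order. The colored set $S$
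is {\it blocked} if at most $5s$ pairs are empty. It is {\it rigid} if, for some
order, at most $5s$ pairs are weak. The order expresses the fact that a cycle of
vertices, each held in place only by the next, can be rotated. Put
\[
\ell_S=\frac{cs}{kN},\qquad\gamma_S=\ell_S-\ln k .
\]

\noindent{\bf Claim 1.} {\it Let $c\le2q\ln q$. W.h.p.\ there is no rigid set
with $\gamma_S\le\gamma_*-\epsilon/2$, and no blocked set with
$\gamma_S\le\ln2-\ln\ln q-\epsilon/2$.}
\medskip

A rigid set is blocked, and a blocked set spans at least $qs/10$ edges. The
expected number of $s$-sets with that many edges is at most
$[(eN/s)(28s\ln q/N)^{q/10}]^s$. The sum of this over $s\le N/\ln^2q$ tends to
zero, so we may assume $s>N/\ln^2q$.

Cut the order into $\lceil\ln^3q\rceil$ consecutive layers of equal size, up to
rounding. Fix $S$, $\sigma$ and the layers. Let $Y$ count the pairs that are
empty or whose only edge leads to a strictly higher layer. Rigidity implies
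$Y\le5s$. We show that, whenever $\gamma_S\le2\ln\ln q$,
\begin{equation}\label{eq:LD}
\Pr(Y\le5s)\le
\exp\left\{-s\ln q\,\big[\min(3,e^{-1-\gamma_S})-o(1)\big]\right\}.
\end{equation}

A {\it cell} is the intersection of a color class and a layer. For a cell $Q$
put $x_Q=c|Q|/N$. Let $x_a=c|S_a|/N$, and let $x_{a,v}$ be the sum of $x_Q$ over
the cells of color $a$ in layers above $v$. The pair $(v,a)$ is counted by $Y$
with probability
\[
p_{v,a}(x)=e^{-x_a}(1+x_{a,v}).
\]
Condition on the numbers $m_{PQ}$ of edges between cells of different colors,
and put $y_{v,Q}=m_{PQ}/|P|$ for $v\in P$. A Poisson variable of mean $\mu$
equals $m$ with probability at most $e^{-(\sqrt m-\sqrt\mu)^2}$. The
conditioning event therefore has probability at most
$\exp(-\frac12\sum_{v,a}J_{v,a})$, where
\[
J_{v,a}=\sum_{Q\subseteq S_a}\big(\sqrt{y_{v,Q}}-\sqrt{x_Q}\big)^2 .
\]
Given this event, the numbers of edges from $v$ to $Q$ are distributed as
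independent Poisson variables of means $y_{v,Q}$, conditioned on their totals
over each cell. The totals equal their means, so dropping this last condition
costs a factor polynomial in $N$. The exponential Markov inequality with
parameter $\theta=\ln\ln q$ now gives
\[
\Pr(Y\le5s)\le e^{5\theta s+o(N)}\max_y\,
\exp\Big\{-\sum_{v,a}\big[\tfrac12J_{v,a}+(1-e^{-\theta})p_{v,a}(y_v)\big]\Big\}.
\]
Suppose $x_a\le\ln^2q$. If $J_{v,a}\le2q^{-1/2}$, then Cauchy--Schwarz gives
$\sum_{Q\subseteq S_a}|y_{v,Q}-x_Q|=o(1)$, and so
$p_{v,a}(y_v)=(1+o(1))p_{v,a}(x)$. Whatever the value of $J_{v,a}$, the square
bracket is thus at least $(1-o(1))\min(p_{v,a}(x),q^{-1/2})$.

Let $x_0=\ln q-4\ln\ln q$. A color with $x_a<x_0$ contributes at least
$(1-o(1))\ln^4q/q$ for every vertex of another color. If there are $4q/\ln^3q$
or more such colors, (\ref{eq:LD}) follows. Otherwise discard them. The set $K'$
of remaining colors has size $k'=k[1-O(\ln^{-3}q)]$, and
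$p_{v,a}(x)\le q^{-1/2}$ for $a\in K'$. We may include the terms with
$a=\sigma(v)$ or $x_a>\ln^2q$, since they add only $o(1)$ per vertex.

Rank the vertices $1,\dots,s$ compatibly with the layers, and let $H_a$ be the
average of ${\rm rank}/s$ over $S_a$. For $x_a\le\ln^2q$, the average of
$1+x_{a,v}$ over $v\in S$ is at least $1+x_a(H_a-2/\ln^3q)\ge x_aH_a$. By
Jensen's inequality, $\sum_a|S_a|\ln H_a\ge\ln(s!/s^s)\ge-s$. Hence
$\sum_{a\in K'}\ln H_a\ge-k\ell_S/x_0$. Since also $\sum_ax_a=k\ell_S$, the
inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:amgm}
\sum_{a\in K'}x_aH_ae^{-x_a}\ge
k'x_0\exp\Big(-\frac{k\ell_S}{k'}-\frac{k\ell_S}{k'x_0}\Big)
\ge(1-o(1))\,e^{-1-\gamma_S}\ln q .
\end{equation}
This proves (\ref{eq:LD}). If $Y$ counts only empty pairs, the same proof with
$p_{v,a}=e^{-x_a}$ gives (\ref{eq:LD}) with $e^{-\gamma_S}/\ln q$ in place of
$e^{-1-\gamma_S}$.

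The coloring is proper with probability at most $e^{-s\ell_S/2+o(N)}$,
independently of $Y$. There are at most $q^{(1+o(1))s}$ choices of $K$, $S$,
$\sigma$ and layers. So a rigid set with given $s$ and $k$ exists with
probability at most
\[
\exp\left\{s\left[\ln q-\tfrac12\ell_S-\min(3,e^{-1-\gamma_S})\ln q
+o(\ln q)\right]\right\}.
\]
The exponent is negative if the minimum equals $3$. Otherwise
$\ell_S=(1-o(1))\ln q$ and $e^{-1-\gamma_S}\ge e^{\epsilon/2}/2$, so it is again
negative. The computation for blocked sets is the same, and Claim 1 follows.

\medskip
We next show that there is no other obstacle. Let $\gamma\le\ln\ln q$ and
$q_1=\lceil0.6q\rceil$. A random graph of connectivity below $2(k-1)\ln(k-1)$ is
$k$-colorable w.h.p.\ \cite{AN}. We may therefore fix a proper coloring $\tau^*$
of $G$ with classes $T_1,\dots,T_{q_1}$, in decreasing order of size.

\medskip\noindent{\bf Claim 2.} {\it W.h.p., jumps of size $\ln^CN$ join every
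proper coloring either to $\tau^*$, or to a coloring that has a rigid set $S$
with
\begin{equation}\label{eq:stage}
K=\{i+1,\dots,q\},\qquad |S|\le N[1-(i-1)/q_1],
\end{equation}
for some $1\le i\le q_1$. The same holds for jumps of size one, with ``blocked''
in place of ``rigid''.}
\medskip

Assume that the second alternative fails. We install the classes of $\tau^*$ one
at a time, outside a small exceptional set $E$ that is initially empty. At the
start of stage $i$, the vertices of $T_j\setminus E$ have color $j$ for $j<i$,
and those of $U=(T_i\cup\dots\cup T_{q_1})\setminus E$ have colors at least $i$.
Let $A\subseteq U$ be the set of vertices that currently have color $i$. We
prove below the following emptying step.

\medskip
$(*)$ {\it For each $\eta>0$, if $|E|/N$ is small enough and $|A|>\eta N$, there
is a jump that removes a vertex from $A$. It changes only vertices of $U$, and
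gives them colors in $K=\{i+1,\dots,q\}$.}
\medskip

Apply $(*)$ until $|A|\le\eta N$. Add to $E$ the set $A$ and all neighbors of
$A\cup E$. Then give color $i$ to the vertices of $T_i\setminus E$, one at a
time. This completes stage $i$. Using (G1) and choosing the constants backward
from the last stage, we can make the final $|E|/N$ as small as we wish.

The coloring now agrees with $\tau^*$ outside $E$, and $G[E]$ is $2$-degenerate
by (G1). Call the colors above $q_1$ spare, and fix a proper coloring of $G[E]$
by spare colors. The colorings of a $2$-degenerate graph with at least four
colors are connected by single-vertex moves \cite{DFFV}. So the vertices that
currently have spare colors can be brought to this fixed coloring, using spare
colors only. The rest of $E$ can then follow, one vertex at a time. Finally each
vertex of $E$ takes its color in $\tau^*$.

To prove $(*)$ we peel the graph in levels, extending the whitening procedure of
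\cite{Par} by a second kind of step. Choose $\eta'$ so that any $\eta'N$
vertices have at most $\eta N/3$ neighbors. Let $X$ consist of the vertices that
are adjacent to $E$, have degree above $\Delta$, or lie on a cycle shorter than
$g$. For $\Delta$ large and $|E|/N$ small, we have
$|X|\le N\min(\eta/3,\eta'/q)$. The jump will change no vertex of $X$. Write
$G'=G-X$.

Start with $S=U\setminus A$, colored by the current coloring $\sigma$. While
$|S|>\eta'N$, we remove a set of vertices of $S\setminus X$ and call it the next
level. By assumption $S$ is not rigid, and at most $|S|$ pairs belong to
vertices of $X$. There are two cases.

In the first case, at least $|S|$ empty pairs belong to vertices of
$S\setminus X$. The new level consists of these vertices, of which there are at
least $|S|/q$. Each such $v$ receives a target color $a(v)$ for which $(v,a(v))$
is empty.

In the remaining case, draw an arc $v\to u$ within $S\setminus X$ whenever $vu$
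is the only edge from $v$ to $S_{\sigma(u)}$. Let $F(W)$ be the least number of
upward arcs within $W$, over all orders of $W$. Placing $S\cap X$ at the bottom
of the order shows that $F(S\setminus X)\ge3|S|$. The new level is a minimal
nonempty $W\subseteq S\setminus X$ with $F(W)\ge2|W|+|W|^2/N$. Each edge carries
at most one upward arc, so (G1) gives $|W|>\xi N$ for a constant $\xi>0$. For a
partition $W=W_1\cup W_2$ into nonempty parts, ordering $W_1$ below $W_2$ and
using minimality gives
\begin{equation}\label{eq:exp}
\#\{\mbox{arcs from $W_1$ to $W_2$}\}\ge F(W)-F(W_1)-F(W_2)
\ge\frac{2|W_1||W_2|}N\ge\xi\min(|W_1|,|W_2|).
\end{equation}
In both cases the level has linear size, so the number of levels is bounded
independently of $N$.

Through each vertex $v$ of a level $W$ of the second kind we need a short random
cycle that does not come back close to itself. By (\ref{eq:exp}) and Hoffman's
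circulation theorem \cite{Hof}, the arcs of $W$ carry a circulation with values
in $[1,\Delta/\xi]$. Divide it by $2\Delta^2/\xi$ and add holding probabilities.
The result is a lazy doubly stochastic matrix $P$ whose conductance is bounded
below. The Cheeger inequality for lazy non-reversible chains \cite{Mih} gives
$|P^t(x,y)-1/|W||\le e^{-\kappa t}$ for a constant $\kappa>0$.

Run this chain from $v$ for $T=3\lceil2\kappa^{-1}\ln N\rceil$ steps,
conditioned to end at $v$. Take two times at cyclic distance at least
$\alpha\ln N$. They cut $[0,T]$ into three intervals. One has length at least
$T/3$, and its transition probability cancels the normalization $P^T(v,v)$ up to
a factor $2$. Another has length at least $\frac\alpha2\ln N$, so its transition
probabilities are at most $N^{-\beta'}$, with $\beta'=\beta'(\alpha)>0$. The
third sums to one. Hence the two positions are within distance $r$ in $G'$ with
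probability at most $2\Delta^{r+1}N^{-\beta'}$. Likewise, the position at a time
in $[\alpha\ln N,T-\alpha\ln N]$ is any given vertex with probability at most
$2N^{-\beta'}$.

In particular the walk leaves $v$ w.h.p., and we condition on this. Erasing the
loops of its first excursion gives a directed cycle $\Gamma$ through $v$, of
length between $2$ and $T$. Distances along $\Gamma$ are at most the cyclic
distances of the corresponding times. So for each $\alpha>0$ there is $\beta>0$
with the following properties.

(C1) Any given vertex lies on $\Gamma$, at distance at least $\alpha\ln N$ from
$v$ along $\Gamma$, with probability at most $N^{-\beta}$.

(C2) W.h.p., any two vertices at distance at least $\alpha\ln N$ along $\Gamma$
are at distance more than $\beta\ln N$ in $G'$.

We now prove the following by induction on the level of a vertex $v$. There is a
random proper recoloring, with new colors in $K$, whose set $D_v$ of changed
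vertices contains $v$. This set is connected, has size polylogarithmic in $N$,
and lies in the levels up to that of $v$. Moreover, for each $\alpha>0$ there is
$\beta>0$ such that, for every vertex $x$,
\begin{equation}\label{eq:spread}
\Pr\big(x\in D_v,\ {\rm dist}_{G[D_v]}(v,x)>\alpha\ln N\big)\le N^{-\beta}.
\end{equation}

If the level of $v$ is of the first kind, let $\Gamma=\{v\}$. Otherwise let
$\Gamma$ be the random cycle, and let the target $a(x)$ of $x\in\Gamma$ be the
color of its successor. The {\it children} of $x\in\Gamma$ are its neighbors of
color $a(x)$, other than its successor. They all lie in lower levels. Sample
independently a recoloring $D_u$ for each child $u$. Form an abstract graph from
disjoint copies of $\Gamma$ and of the graphs $G[D_u]$, by joining each child to
its parent. Its natural map to $G'$ is injective on every neighborhood. A
{\it collision} is a pair of distinct non-adjacent vertices of the abstract
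graph whose images are equal or adjacent.

Since $G'$ has girth at least $g$, colliding vertices are at abstract distance
at least $g-1$. They cannot lie in the same $D_u$, because $G[D_u]$ is induced.
Fix a small $\alpha'>0$. By (\ref{eq:spread}) and independence, w.h.p.\ no
vertex at depth more than $\alpha'\ln N$ in some $D_u$ collides with any of the
polylogarithmically many vertices of the other pieces. Any remaining collision
gives two vertices of $\Gamma$ at distance at least $g-2\alpha'\ln N-3$ along
$\Gamma$, and at most $2\alpha'\ln N+3$ in $G'$. For small $\alpha'$, (C2)
excludes this w.h.p. We condition on the absence of collisions.

Now perform all the recolorings $D_u$, and give each $x\in\Gamma$ its target.
Every neighbor of $x$ that had color $a(x)$ has changed its color, and there are
no further edges between the pieces. The result is therefore proper. To check
(\ref{eq:spread}), take $\alpha'$ much smaller than $\alpha$. A vertex at depth
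more than $\alpha\ln N$ in $D_v$ either has depth more than $\alpha'\ln N$ in
some $D_u$, or is within distance $\alpha'\ln N+1$ of a vertex of $\Gamma$ that
is at least $\frac\alpha2\ln N$ from $v$. The induction hypothesis handles the
first possibility. For the second, sum (C1) over a ball of at most
$\Delta^{\alpha'\ln N+2}$ vertices. This completes the induction.

When the peeling stops, some $v\in A\setminus X$ has no neighbor in $S$. Treat
it as a last level of the first kind, with any target in $K$. Its recoloring
proves $(*)$. If we assume that no set is blocked, only the first case occurs.
Then $D_v$ is an induced tree, which can be recolored one vertex at a time,
children before parents. This proves Claim 2.

To combine the two claims, suppose that $\gamma\le\bar\gamma$ with
$|\bar\gamma|\le\ln\ln q$. For a set as in (\ref{eq:stage}), put
$u=(i-1)/q\le0.6$. Then $\ell_S\le(\ln q+\bar\gamma)(1-0.6u)+o(1)$ and
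$\ln k\ge\ln q-2u-o(1)$. Hence
\begin{equation}\label{eq:gS}
\gamma_S\le\bar\gamma-\tfrac12u\ln q+o(1).
\end{equation}
Under the hypothesis of (I) or (III), Claim 1 thus excludes the second
alternative of Claim 2. This proves (I) and (III).

For the upper bound in (II), note that a given assignment is proper with
probability at most $e^{-N\ell/2+o(N)}$. If $\gamma>\ln\ln q$, then $\Lambda<1$
and it suffices to count all proper colorings. Otherwise, every component except
that of $\tau^*$ contains a coloring with a rigid set as in (\ref{eq:stage}). By
Claim 1, this set has $\gamma_S\ge-1$. Then (\ref{eq:gS}) with
$\bar\gamma=\gamma$ gives $u=o(1)$ and $\gamma_S\le\gamma+o(1)$, and it follows
that $s=(1-o(1))N$. There are $q^{(1+o(1))N}$ choices of the whole coloring, the
set and its layers. By (\ref{eq:LD}), the expected number of such colorings is
at most $\exp\{N[\Sigma(c)+o(\ln q)]\}$. Markov's inequality gives the upper
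bound in (\ref{eq:main}).

\medskip
We turn to the lower bound in (II). Near-equality in (\ref{eq:amgm}) suggests
the construction. Whole color classes should be ordered, and higher classes
should be slightly larger.

Fix a large integer $R=R(\epsilon)$, and put $B=R\lceil e^{\sqrt{\ln q}}\rceil$
and $L=2\ln q$. Split the colors into palettes $K_1,\dots,K_B$ of sizes
$k_j=q/B+O(1)$. Give palette $j$ a {\it height} $r_j\in\{1,\dots,R\}$, using
each height equally often. Set
\begin{equation}
\ell_j=\ell+\ln(r_j/R)+b,
\end{equation}
where $b$ is determined by $\sum_jk_j\ell_j=c$. Thus
$b=\ln R-R^{-1}\ln R!+o(1)$, which is close to $1$ for large $R$. Split the
vertices into fixed blocks $V_j$ of sizes $N_j=Nk_j\ell_j/c$, up to rounding.
The vertices of $V_j$ have height $r_j$. An assignment is {\it balanced} if it
colors each $V_j$ from $K_j$, with classes of size $N_j/k_j+o(N)$. The relative
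tolerance here tends to zero sufficiently slowly.

Let $n_{v,a}$ be the number of edges from $v$ to color $a$. For $v\notin V_j$
and $a\in K_j$ these are, in the limit $N\to\infty$, independent Poisson
variables of mean $\ell_j\le L$. Note that $e^{-\ell_j}=O(1/q)$. Call $(v,j)$
{\it defective} if some $a\in K_j$ has $n_{v,a}=0$, or if the height of $v$ is
at most $r_j$ and some $a\in K_j$ has $n_{v,a}=1$. Its limiting probability
$p_{v,j}$ satisfies
\begin{equation}\label{eq:cost}
\sum_{v\notin V_j}p_{v,j}\le(1+o(1))Nk_je^{-\ell_j}\ell_j\frac{r_j}R
=(1+o(1))N_j\,\ell\,e^{-\gamma-b}
\le N_j\Big(\Lambda+\frac{\epsilon^2}2\ln q\Big),
\end{equation}
provided $R$ is large enough.

We penalize defects without biasing the degrees. Let $d=\sum_{a\in K_j}n_{v,a}$,
which does not depend on the assignment. Let $p(d)$ be the probability of a
defect when the $d$ edges lead to independent uniform colors of $K_j$. If
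$d<k_j(\ell_j-1)$, put $f_{v,j}=1$. Otherwise $p(d)=O(L/B)=o(1)$, and we put
\begin{equation}
f_{v,j}=\frac{1-(1-1/B)\,{\bf 1}\{(v,j)\mbox{ defective}\}}{1-(1-1/B)\,p(d)} .
\end{equation}
This weight is invariant under permutations of $K_j$, and it has mean one for
every $d$. It satisfies $1/B\le f_{v,j}\le1+o(1)$ and
$\Var f_{v,j}\le(1+o(1))p_{v,j}$. Let
$w(\sigma)=\prod_j\prod_{v\notin V_j}f_{v,j}$, and let $Z$ be the sum of $w$
over balanced proper colorings. Edges between blocks are never monochromatic, so
$Z=\prod_jZ_j$, where $Z_j$ is the sum of $\prod_{v\notin V_j}f_{v,j}$ over the
balanced proper colorings of $G[V_j]$. Define
\[
\Omega_j=k_j^{N_j}(1-1/k_j)^{N_jk_j\ell_j/2},\qquad
\Omega=\prod_j\Omega_j=e^{N[\ln q-\ell/2+o(\ln q)]}.
\]

\noindent{\bf Claim 3.} {\it W.h.p.\ $Z\ge e^{-o(N)}\Omega$.}
\medskip

We use the second moment method of \cite{AN}, followed by concentration as in
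\cite{Fri}. Fix $j$ and write $k=k_j$. The following result is known
\cite{ACO,BCE}. At connectivity $d<2(k-1)\ln(k-1)$, the logarithm of the number
of $k$-colorings per vertex converges in probability to
$\ln k+\frac d2\ln(1-1/k)$. It applies to $G[V_j]$, since
$\ln k=(1-o(1))\ln q$. Condition on the number of edges of $G[V_j]$, which is
$N_jk\ell_j/2+o(N)$ w.h.p. Unbalanced colorings are negligible by Markov's
inequality, so w.h.p.\ there are $e^{o(N)}\Omega_j$ balanced proper colorings.

For two of them, let $\rho_{aa'}$ be $k$ times the fraction of $V_j$ that has
color $a$ in the first and $a'$ in the second. In the limit, $\rho$ is doubly
stochastic. Put $\chi=\sum\rho_{aa'}^2-1$. A random edge is proper in both
colorings with probability $(1-1/k)^2[1+\chi/(k-1)^2]$. By Markov's inequality,
w.h.p.\ the number of pairs with overlap $\rho$ is, for all $\rho$, at most
\begin{equation}\label{eq:pairs}
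e^{o(N)}\Omega_j^2\exp\Big\{N_j\Big[-\frac1{k^2}\sum_{a,a'}h(k\rho_{aa'}-1)
+\frac{k\ell_j\chi}{2(k-1)^2}\Big]\Big\}.
\end{equation}
Since $h(u)/u^2$ decreases,
$k^{-2}\sum h(k\rho_{aa'}-1)\ge\chi(\ln k-1)/(k-1)$. Fix a graph $G[V_j]$ with
these properties.

The values $f,f'$ of $f_{v,j}$ under the two colorings satisfy
\begin{equation}\label{eq:schur}
\E ff'\le1+\frac{\chi}{k-1}\Var f .
\end{equation}
To see this, condition on $d$, and expand $f$ orthogonally as a function of $d$
independent uniform colors. Each component of order $r\ge1$ is a tensor
$\psi\in{\cal V}^{\otimes r}$, where ${\cal V}$ is the space of mean-zero
functions of one color. It is invariant under color permutations, so the
components of order one vanish. On ${\cal V}$, the matrix $\rho$ has operator
norm at most one and squared Frobenius norm $\chi$. The permutations act
irreducibly on ${\cal V}$. By Schur's lemma, the partial trace of
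$\psi\psi^{\sf T}$ onto any one factor is $\|\psi\|^2/(k-1)$ times the identity.
Writing $\rho_i$ for $\rho$ acting on the $i$th factor, we obtain for $r\ge2$
\[
\langle\psi,\rho^{\otimes r}\psi\rangle\le
\|\rho_1^{\sf T}\psi\|\,\|\rho_2\psi\|=\frac{\chi}{k-1}\|\psi\|^2 .
\]
Summing over the components and averaging over $d$ proves (\ref{eq:schur}).

The neighborhoods in $V_j$ of the vertices $v\notin V_j$ are independent. Hence
$\E Z_j=e^{o(N)}\Omega_j$. By (\ref{eq:cost}), (\ref{eq:pairs}) and
(\ref{eq:schur}), the overlap $\rho$ contributes to $\E Z_j^2$ at most
\[
e^{o(N)}\Omega_j^2\exp\Big\{-\frac{N_j\chi}{k-1}
\Big[\Sigma(c)-\frac{\epsilon^2}2\ln q-o(\ln q)\Big]\Big\}
\le e^{o(N)}\Omega_j^2 .
\]
The Paley--Zygmund inequality gives $Z_j\ge\frac12\E Z_j$ with probability
$e^{-o(N)}$. Changing one neighborhood changes $\ln Z_j$ by at most $\ln(2B)$.
The bounded differences inequality therefore gives
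$\ln Z_j\ge\ln\Omega_j-o(N)$ w.h.p., which proves Claim 3.

\medskip
It remains to show that most of this weight lies in small valleys. As in
\cite{ACO,Mol}, we do so by excluding certain subgraphs in a planted model. Let
$\eta=1/\ln q$, take $\xi$ from (G1), and put $\delta=\eta\xi$. Choose a
constant $M\ge1/\eta$ so large that $\binom Nz\le2^{\xi N}$ for $z\le2\xi N/M$.

Consider a forest in $G$ with $t\in[\xi N,2\xi N]$ vertices and $z\le t/M$
rooted trees, in which each vertex has a target color $\tau(v)\ne\sigma(v)$. An
edge $vu$ carries the arc $v\to u$ if $\tau(v)=\sigma(u)$. A vertex is
{\it costly} in any of three cases:

(a) it has no outgoing arc in the forest;

(b) it has exactly one, and this arc does not lead to a smaller height;

(c) the edge to its parent carries both arcs.

\noindent We call it an {\it escape forest} if every edge carries an arc, and if
at most $6\eta t$ vertices can be marked as exceptional so that two conditions
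hold. For every unmarked $v$, the number $n_{v,\tau(v)}$ equals the out-degree
of $v$ in the forest. At least $t/(7R)$ unmarked vertices are costly.

A balanced proper coloring $\sigma$ is {\it good} if it has no escape forest and
\begin{equation}\label{eq:gen}
\prod_v\Big(1+\sum_{a\ne\sigma(v)}L^{-n_{v,a}}\Big)\le L^N .
\end{equation}

\noindent{\bf Claim 4.} {\it Under (G1) and (G2), the $\delta$-valley of a good
coloring contains at most $L^{4N}$ proper colorings.}
\medskip

For any assignment $\tau$, let $D$ be the set where it differs from $\sigma$.
Draw arcs on the edges of $G[D]$ by the rule above. A {\it follower} is a vertex
of $D$ with exactly one outgoing arc, which leads to a smaller height. Let $D^*$
consist of the non-followers and all vertices reachable from them. Let
$\Phi(\tau)$ be the number of vertices in those weakly connected components of
$D^*$ that have more than $M$ vertices. A chain of followers has at most $R$
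vertices, so whether a vertex is counted by $\Phi$ depends only on a ball of
bounded radius. By (G2), one single-vertex change alters $\Phi$ by $o(N)$.

Suppose that $\Phi$ reaches $\xi N$ along a path from $\sigma$ with
$H\le\delta N$. At the first such time, $t=\Phi(\tau)\le2\xi N$. Take a rooted
spanning tree of each large component. Mark the vertices that lie on a
monochromatic edge of $\tau$, or on a non-forest edge spanned by these $t$
vertices. By (G1), there are at most $2\delta N+2(\eta t+z)\le6\eta t$ of them.
For every other vertex, $n_{v,\tau(v)}$ equals its out-degree $i(v)$ in the
forest.

Let $\nu$ vertices be costly or marked. The sum $\sum_v(i(v)-1)$ equals the
number of edges with two arcs, minus $z$. It follows that
$\sum_{i(v)\ge2}(i(v)-1)\le\nu$. A non-follower is costly, is marked, or has
$i(v)\ge2$. So there are at most $2\nu$ non-followers, and at most $3\nu$ forest
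arcs leave them. Non-forest arcs end at marked vertices. The followers are
therefore covered by at most $4\nu$ chains, which gives
$t\le2\nu+4R\nu\le6R\nu$. At least $t/(6R)-6\eta t\ge t/(7R)$ unmarked vertices
are thus costly. This is an escape forest, contrary to assumption.

Hence $\Phi(\tau)<\xi N$ for every proper $\tau$ in the valley. By (G1), each
component of $D^*$ then carries at most three arcs per vertex. Each vertex of
$D\setminus D^*$ has one outgoing arc. Since $\tau$ is proper, the out-degree of
$v\in D$ is $n_{v,\tau(v)}$, so $\sum_{v\in D}n_{v,\tau(v)}\le3N$. Every such
$\tau$ contributes at least $L^{-3N}$ to the expansion of the product
(\ref{eq:gen}). Claim 4 follows.

\medskip\noindent{\bf Claim 5.} {\it There is $\zeta>0$ such that w.h.p.\ the
balanced proper colorings that are not good have total weight at most
$e^{-\zeta N}\Omega$.}
\medskip

We restrict to graphs in which each block has $N_jk_j\ell_j/2+o(N)$ edges. Fix a
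balanced $\sigma$. Given these edge counts, it is proper with probability
$e^{o(N)}\prod_j(1-1/k_j)^{N_jk_j\ell_j/2}$. Let $\E_\sigma$ refer to the
Poisson multigraph with no monochromatic edges, in which the other intensities
inside $V_j$ are multiplied by $k_j/(k_j-1)$. The given edge counts have
probability $e^{-o(N)}$ in this model. Summing over $\sigma$ and using Markov's
inequality, it suffices to show that
$\E_\sigma[w\,{\bf 1}\{\sigma\mbox{ not good}\}]$ is exponentially small.

Number the colors palette by palette. For $a<a'$, let $m_{aa'}$ be the number of
edges between the two classes. Its mean is $\mu_{aa'}=(1+o(1))N\ell/q$. The
vector $m$ has probability $e^{-I(m)+o(N)}$, where
$I(m)=\sum\mu_{aa'}h(m_{aa'}/\mu_{aa'}-1)$. Given $m$, the edge ends are placed
independently in their classes and matched uniformly.

We compare this with a model in which the $n_{v,a}$, for $a\ne\sigma(v)$, are
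independent Poisson variables with their limiting means. Let $\Pr_w$ be that law
multiplied by $w$. It is a probability law, under which different pairs
$(v,j)$ are still independent. Put $m^+_{aa'}=\sum_{\sigma(v)=a}n_{v,a'}$ and
$m^-_{aa'}=\sum_{\sigma(v)=a'}n_{v,a}$, and match the ends uniformly when
$m^+=m^-$. Poisson variables conditioned on their sum are multinomial.
Consequently
\begin{equation}\label{eq:half}
\E_\sigma[w\,{\bf 1}\{\mbox{not good}\}]\le
e^{o(N)}\sum_me^{I(m)}\,{\Pr}_w(m^+=m^-=m,\ \mbox{not good}).
\end{equation}

We first discard atypical $m$. The vectors $m^+$ and $m^-$ are independent under
$\Pr_w$, because each weight $f_{v,j}$ involves colors on only one side of
$\sigma(v)$. A weight $f=f_{v,j}$ is color-symmetric and preserves the law of
$d$, so it preserves the means of the $n_{v,a}$. Let $\lambda=1+o(1)$ be an
upper bound for all the weights. For any centered linear function $y$ of the
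variables on which $f$ depends,
\[
\E fe^y=1+\E f(e^y-1-y)\le1+\lambda(\E e^y-1)\le(\E e^y)^\lambda .
\]
Chernoff's bound therefore holds for $m^\pm$ with $\lambda h(u/\lambda)$ in
place of $h(u)$. For $\lambda$ close to one, $\lambda h(u/\lambda)\ge\frac23h(u)$
for all $u\ge-1$. This follows from the monotonicity of $h(u)/u^2$ when $u\ge0$,
and from its continuity on $[-1,0]$. So the term $m$ of (\ref{eq:half}) is at
most $e^{-I(m)/3+o(N)}$. We may thus assume $I(m)\le\zeta'N$, where
$\zeta'\le\xi/2$ is a constant so small that all $m_{aa'}\ge\mu_{aa'}/2$. It
remains to bound the probability in (\ref{eq:half}) by $2e^{-\xi N}$.

Under $\Pr_w$, the mean of $L^{-n_{v,a}}$ is $O(1/q)$. By Markov's inequality,
(\ref{eq:gen}) fails with probability at most $[O(1)/L]^N\le e^{-N}$.

Now count candidates for an escape forest, with $t$ and $z$ given. There are
$e^{O(t)}$ choices of a plane forest with its arcs and marks, including a record
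of which vertices have a target in their own palette. There are at most
$\binom Nzq^z$ choices of the roots and their targets. For every other vertex,
the arc joining it to its parent fixes either its color or its target. Since
classes have size at most $2N/q$, this leaves at most $2N$ choices of the vertex
and its target. The count gains a factor $O(1/B)$ for each vertex that is in
case (c) or whose target lies in its own palette.

Next we bound the probability of a candidate. Write $(x)_i$ for the falling
factorial. Let $i_{v,a}$ be the number of forest edges from $v$ to color $a$,
and $e_{aa'}$ the number between colors $a$ and $a'$. Given the $n_{v,a}$, the
matching contains the forest with probability at most
\[
\frac{\prod_{v,a}(n_{v,a})_{i_{v,a}}}{\prod_{a<a'}(m_{aa'})_{e_{aa'}}}
\le\Big(\frac qN\Big)^{t-z}\prod_{v,a}(n_{v,a})_{i_{v,a}} ,
\]
since $(m)_i\ge(m/e)^i$ for $i\le m$. We drop the condition on $m^\pm$ and
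average over the vertices independently. A vertex of forest degree $\deg v$
contributes at most $2(2L)^{\deg v}$. If it is unmarked, the condition
$n_{v,\tau(v)}=i_{v,\tau(v)}$ gives a further factor $O(1/q)$.

Suppose in addition that $v$ is in case (a) or (b), and that $\tau(v)\in K_j$
with $v\notin V_j$. Then $(v,j)$ is defective. Either $f_{v,j}\le2/B$, or
$d<k_j(\ell_j-1)$. The latter event has probability at most
$e^{-k_j/(2L)}\le1/(qB)$, and weighting by falling factorials only makes it less
likely. We again gain a factor $O(1/B)$.

Every unmarked costly vertex has thus gained a factor $O(1/B)$, either in the
count or in the probability. The expected number of escape forests with the
given $t$ and $z$ is at most
\begin{equation}
\binom Nzq^zN^{t-z}\Big(\frac qN\Big)^{t-z}q^{-t+6\eta t}L^{O(t)}B^{-t/(7R)}
\le\big[L^{O(1)}B^{-1/(7R)}\big]^t\le e^{-2t}.
\end{equation}
Here we used $q^\eta=e$ and the fact that $B$ outgrows every power of $L$. The
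sum over $t\ge\xi N$ and $z$ is at most $e^{-\xi N}$, which proves Claim 5.

By Claims 3 and 5, the good colorings have total weight at least
$e^{-o(N)}\Omega$ w.h.p. The denominators of the weights depend only on the
degrees. By (\ref{eq:cost}) and the law of large numbers, w.h.p.\ every $\sigma$
satisfies $\ln w(\sigma)\le N[\Lambda+\frac{\epsilon^2}2\ln q+o(\ln q)]$. With
Claim 4, this gives
\[
\cN^*(\delta)\ge\frac{e^{-o(N)}\Omega}{L^{4N}\max_\sigma w(\sigma)}
\ge e^{N[\Sigma(c)-\epsilon^2\ln q]},
\]
and the proof of the Theorem is complete.

\medskip
The table places these results among the known large-$q$ transitions. Each entry
gives $c/q-\ln q$ up to $o(1)$.

\begin{center}
\begin{tabular}{|l||c|c|}\hline
transition & $c/q-\ln q$ & source\\ \hline\hline
loss of single-vertex connectivity & between $\ln2-\ln\ln q$ and $\ln2-1$ & (III), (II)\\ \hline
onset of extensively separated clusters & $\ln2-1$ & (I), (II)\\ \hline
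non-trivial cavity solution, $c_d$ & $\ln\ln q+1-\ln2$ & \cite{KPW,ZK}, heuristic\\ \hline
reconstruction on trees & $\ln\ln q+O(1)$ & \cite{Sly}\\ \hline
freezing of typical colorings & $\ln\ln q+1$ & \cite{Mol}\\ \hline
\end{tabular}
\end{center}

The picture of \cite{MPWZ}, in which one cluster gives way to exponentially
many, is thus correct for large $q$. The change does not occur at $c_d$,
however. In a window of width about $q(\ln\ln q+2-2\ln2)$ below $c_d$ the
complexity is already positive. It rises from zero, on the scale $\ln q$, along
the curve $(\frac12-e^{-1-\gamma})\ln q$. The colorings that realize it are
atypical, with color classes of slightly different sizes arranged in a
hierarchy. Statements (II) and (III) also show that the zero-temperature Glauber
dynamics ceases to be irreducible at $c=(1+o(1))q\ln q$.

We close with what remains open. Our estimates need $q$ to be large, so they
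give no values for $q=3,4,5$, and they do not sharpen the bounds on $c_q$. We
expect (III) to be sharp as well, so that single-vertex moves fail strictly
before polylogarithmic jumps do, but we have not proved this.

\end{document}
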